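\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

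\title{Symplectic leaves of Coulomb branches with symmetrizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the symplectic leaves of the Coulomb branch of every quiver gauge theory with symmetrizers, with their closure relations and transversal slices. They are given by the decay and fission rule conjectured in physics. Normalizations of leaf closures are again Coulomb branches with symmetrizers. We classify the nonabelian theories with an isolated singularity. In every even dimension at least six, this gives an isolated symplectic singularity with trivial local fundamental group which is neither a minimal nilpotent orbit closure nor hypertoric. Finally, we settle the comparison with Coulomb branches defined by folding.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a finite quiver with vertex set $I$, and attach a positive integer $d_i$ to each vertex. To these data and a dimension vector $\bv$, Nakajima and Weekes \cite{NW} associate an affine Poisson variety $\cM(\bv)$, the \emph{Coulomb branch with symmetrizers}. When all $d_i=1$, it is the Coulomb branch of \cite{BFN1}. Framed theories are included by adding one vertex. In finite type they give generalized affine Grassmannian slices \cite{BFN2,NW}, and for other symmetrizable Cartan matrices they serve as the definition of such slices. This paper describes their singularities.

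Nakajima asked whether the leaves and transversal slices of a Coulomb branch are again Coulomb branches \cite[\S2]{Nak}. For quivers, simply laced or not, Bourget, Sperling and Zhong predicted the stratification by a rule called \emph{decay and fission} \cite{BSZ}. The resulting conjecture is the basis of the lists of isolated singularities in \cite{BLSS2}.

We prove this description for all quivers and all symmetrizers, allowing loops and multiple edges. Let $\Sigma$ consist of the \emph{good} dimension vectors and the positive multiples of affine null roots (\S\ref{sub:center}). Theorems~\ref{thm:leaves} and~\ref{thm:closure} say the following.
\begin{itemize}
\item Leaves of $\cM(\bv)$ correspond to decompositions $\bv=\beta_1+\dots+\beta_s$ with $\beta_c\in\Sigma$, and the closure order is given by refinement.
\item The transversal slice to a leaf is a germ of the product of the centered Coulomb branches of the $\beta_c$.
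\item The normalization of a leaf closure is the Coulomb branch of an explicit quiver with symmetrizers.
\end{itemize}
The symmetrizers in the last statement can be nontrivial even when $Q$ has none.

The leaves were known for finite type \cite{MW1} and for affine type $A$ \cite{NT}. The closest general result is due to Webster \cite{Web2}. For any gauge theory without symmetrizers, he reduces the classification to that of zero-dimensional leaves of smaller Coulomb branches, and he applies this to quivers. The case with symmetrizers is left open there \cite[Remark~2.4]{Web2}. We use his local models, and Lemma~\ref{lem:dim} is a version of his bracket computation. Our method of restricting monopole operators to a leaf extends that of Muthiah and Weekes \cite{MW2}.

The main new tool is a closed embedding of $\cM(\bv)$ into the Coulomb branch of an ordinary quiver (Theorem~\ref{thm:unfold}). This quiver is built from intervals of lengths $d_i$, and in general it does not come from a group action. The embedding provides explicit generators of the coordinate ring.

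As an application we classify the nonabelian quivers whose centered Coulomb branch has an isolated singularity (Theorem~\ref{thm:list}). This controls all minimal degenerations up to normalization (Corollary~\ref{cor:min}); for finite type these were studied in \cite{MOV}. Beauville asked for isolated symplectic singularities with trivial local fundamental group other than minimal nilpotent orbit closures \cite{Bea}. The examples we know of are four-dimensional \cite{BBFJLS,Ber} or hypertoric \cite{Nam}. Theorem~\ref{thm:new} gives an example of neither kind in each even dimension at least six. The quivers involved were singled out in \cite{BLSS2}, assuming the decay and fission conjecture.

Coulomb branches for symmetrizable Cartan matrices were first defined as fixed points of a diagram automorphism \cite[\S4]{BFN2}; see also \cite{BHM}. Nakajima and Weekes expected the two constructions to agree \cite[\S1]{NW}. We show that the fixed locus is always irreducible with normalization $\cM(\bv)$, and that the two varieties are isomorphic for the usual foldings (Theorem~\ref{thm:fold}). In general the fixed point scheme can fail to be normal or reduced.

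The paper is organized as follows. In \S\ref{sec:def} we recall what we need about Coulomb branches and prove two lemmas on a filtration. In \S\ref{sec:unfold} we construct the embedding. Leaves are classified in \S\ref{sec:leaves}, and their closures are studied in \S\ref{sec:closure}. In \S\ref{sec:isolated} we treat isolated singularities. Folding is discussed in Appendix~\ref{sec:fold}.

\section{Definition}\label{sec:def}

\subsection{A quiver with symmetrizers}
Define bilinear forms on $\ZZ^I=\bigoplus\ZZ\alpha_i$ by
\[
\la\alpha_i,\alpha_j\ra=\frac{\delta_{ij}}{d_i}-\frac{\#\{\text{arrows } i\to j\}}{\gcd(d_i,d_j)},
\qquad (\beta,\gamma)=\la\beta,\gamma\ra+\la\gamma,\beta\ra .
\]
The Cartan matrix is $c_{ij}=d_j(\alpha_i,\alpha_j)$, and every symmetrizable Cartan matrix arises in this way.

We use the definition of \cite[Appendix~C]{NW}. The group $\operatorname{GL}(\bv_i)$ lives on the disk $\Spec\CC[[z^{d_i}]]$, and an arrow $i\to j$ lives on $\Spec\CC[[z^{\gcd(d_i,d_j)}]]$. This agrees with \cite[\S2]{NW} whenever one of $d_i,d_j$ divides the other for each edge. We write $\cA=\cA(\bv)$ for the convolution algebra and $\cM(\bv)=\Spec\cA(\bv)$. Multiplying all $d_i$ by the same integer only rescales the Poisson bracket.

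\subsection{Monopole operators}
We index variables by pairs $k=(i,r)$ with $1\le r\le\bv_i$, and put $d_k=d_i$, $\alpha_k=\alpha_i$. Let $R=\CC[\ft]=\CC[w_k]$ and $W=\prod S_{\bv_i}$. For a coweight $\lambda=(\lambda_k)$ write $d\lambda=(d_k\lambda_k)$ and $\partial_\lambda=\sum d_k\lambda_k\,\partial/\partial w_k$. The algebra $\CC(\ft)[u_k^{\pm1}]$ has the Poisson bracket with $\{u^\lambda,f\}=u^\lambda\partial_\lambda f$ for $f\in\CC(\ft)$, and $\{u_k,u_l\}=\{w_k,w_l\}=0$. Set
\begin{align*}
e_\lambda&=\prod_{k\ne l}(w_k-w_l)^{-\la\alpha_k,\alpha_l\ra\max(d_k\lambda_k-d_l\lambda_l,\,0)},\\
2\Delta(\lambda)&=-\sum_{\{k,l\}}(\alpha_k,\alpha_l)\,|d_k\lambda_k-d_l\lambda_l| .
\end{align*}
There is a grading with $\deg w_k=2$ and $\deg e_\lambda u^\lambda=2\Delta(\lambda)$. The bracket has degree $-2$. There is also a $\ZZ^I$-grading by \emph{charge}, in which $u_k$ has charge $\alpha_k$.

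We use the following facts. See \cite[\S\S5--6]{BFN1}, \cite[Appendix~C]{NW}, \cite{Web1}, and \cite[\S2.1, Lemma~2.1]{Web2}.

\begin{enumerate}
\item[(C1)] $\cA$ is a finitely generated normal graded Poisson subalgebra of $\CC(\ft)[u^{\pm1}]^W$, free over $R^W$. The denominators that occur are products of differences $w_k-w_l$ for equal or adjacent vertices. After inverting them, $\cA$ becomes the algebra of all invariant Laurent polynomials in $u$ with such denominators.

\item[(C2)] For $\lambda$ dominant and $f\in R^{W_\lambda}$, the algebra $\cA$ contains an element
\[
r_\lambda(f)=\sum_{\sigma\in W/W_\lambda}\sigma(fe_\lambda u^\lambda)+\cdots,
\]
homogeneous if $f$ is. The omitted terms involve $u^\mu$ with $\mu$ conjugate to a dominant coweight $<\lambda$. As $f$ runs over bases of the $R^{W_\lambda}$, these elements form a basis of $\cA$.

\item[(C3)] (Factorization.) Group the coordinates of a point $t\in\ft$ into clusters of equal values, with dimension vectors $\beta_1,\dots,\beta_s$. Then $\cA(\bv)$ and $\bigotimes\cA(\beta_c)$ generate the same subalgebra over the local ring $R_t$. Thus $\cM(\bv)$ and $\prod\cM(\beta_c)$ become Poisson isomorphic after \'etale base change to the locus where different clusters are disjoint.
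\end{enumerate}

We write $\pi\colon\cM(\bv)\to\ft/W$ for the integrable system. The variety $\cM(\bv)$ has symplectic singularities \cite{Bel}, \cite[\S2.1]{Web2}. By \cite{Kal} it has finitely many leaves, the open leaf is the smooth locus, and the irreducible closed Poisson subvarieties are exactly the leaf closures. The $\Gm$-action given by the grading preserves each leaf.

\subsection{Center of mass}\label{sub:center}
Let $d_\bv=\operatorname{lcm}\{d_i\mid\bv_i\neq0\}$, and put
\[
\zeta=(d_\bv/d_k)_k,\qquad y=u^\zeta\in\cA^\times,\qquad x=\Big(\sum w_k/d_k\Big)\Big/\Big(\sum 1/d_k\Big).
\]
Then $\{y,x\}=d_\bv y$. The flow of $\log y$ translates all the $w_k$, and the flow of $x$ scales all the $u_k$. With $\kappa=\sum\zeta_k$ we therefore have $\cA[y^{1/\kappa}]=\cA^0\otimes\CC[x,y^{\pm1/\kappa}]$, where $\cA^0\cong\cA/(x,y-1)$ is the Poisson centralizer of $x$ and $y$. Hence
\begin{equation}\label{eq:center}
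\cM(\bv)=(\cM^0(\bv)\times\BA^1\times\Gm)/\mu_\kappa,\qquad \cM^0(\bv)=\Spec\cA^0,
\end{equation}
and $\mu_\kappa$ acts freely. We call $\cM^0(\bv)$ the \emph{centered} Coulomb branch. The \emph{diagonal} of $\ft/W$ is the line where all $w_k$ are equal.

A nonzero dimension vector $\beta$ is \emph{good} if $\Delta(\lambda)\ge1$ for all its coweights $\lambda\notin\ZZ\zeta$. By (C2), this means that the part of $\cA(\beta)$ of degree $\le 1$ is $\CC[y^{\pm1}]$. Every simple root $\alpha_i$ is good. A \emph{null root} is an indivisible dimension vector $\delta$ with connected support, such that $(\delta,\alpha_i)=0$ for all $i$ in the support. We set
\[
\Sigma=\{\text{good vectors}\}\cup\{n\delta\mid n\ge1,\ \delta\text{ a null root}\}.
\]

Given a framing $\bw$, add a vertex $\infty$ with $d_\infty=\operatorname{lcm}(d_i)$ and $\bw_i$ arrows $\infty\to i$. Then $\cM(\bv+\alpha_\infty)$ is the product of the framed Coulomb branch with $\BA^1\times\Gm$. The second factor has coordinates $w_\infty,y$, and the first is written in the variables $w_k-w_\infty$, $u_k$. It is therefore enough to study unframed quivers.

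\subsection{A filtration}
Fix positive rational numbers $\omega_i$, put $\omega_k=\omega_i$ for $k=(i,r)$, and let
\[
H(\mu)=\sum_{k,l}\omega_k\omega_l\,|d_k\mu_k-d_l\mu_l| .
\]
Filter $\cA$ by the largest value of $H$ on the exponents of $u$. The function $H$ is convex and $W$-invariant. It is strictly increasing for the dominance order, because of the summands in which $k,l$ belong to one vertex. So $\gr\cA=\bigoplus_\lambda R^{W_\lambda}r_\lambda$.

Call $\lambda,\mu$ \emph{comonotone} if $(d_k\lambda_k-d_l\lambda_l)(d_k\mu_k-d_l\mu_l)\ge0$ for all $k,l$. This is equivalent to $H(\lambda+\mu)=H(\lambda)+H(\mu)$, and it implies $e_\lambda e_\mu=e_{\lambda+\mu}$. Therefore in $\gr\cA$ we have
\begin{equation}\label{eq:gr}
\begin{gathered}
r_\lambda(f)\,r_\mu(g)=\begin{cases}r_{\lambda+\mu}(fg)&\text{if $\lambda,\mu$ are comonotone,}\\0&\text{otherwise,}\end{cases}\\
\{r_\lambda(1),r_{n\lambda}(f)\}=r_{(n+1)\lambda}(\partial_\lambda f)\qquad(n\ge1).
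\end{gathered}
\end{equation}

For dominant $\lambda,\mu$, the rings $R^{W_\lambda}$ and $R^{W_\mu}$ generate $R^{W_{\lambda+\mu}}$. Indeed, together they contain the coefficients of $\prod_{r\le r_0}(z-w_{i,r})$ for each position $r_0$ where $\lambda+\mu$ jumps, and we can divide these monic polynomials by one another. By Gordan's lemma, $\gr\cA$ is finitely generated.

\begin{Lemma}[cf.\ {\cite[Lemmas~2.7, 3.2]{Web2}}]\label{lem:dim}
A leaf lying over the diagonal has dimension $2$.
\end{Lemma}
\begin{proof}
Let $\fp$ be the ideal of the leaf closure, and let $\lambda\notin\ZZ\zeta$ be dominant. Put $\ell=\sum\lambda_k(w_k-x)$. The constant $\partial_\lambda\ell$ is positive by the Cauchy--Schwarz inequality. Since $\ell$ vanishes on the diagonal, some $\ell^n$ lies in $(\fp\cap R^W)R^{W_\lambda}$. Hence $r_\lambda(\ell^n)\in\gr\fp$.

Applying $\{r_\lambda(1),\cdot\}$ $n$ times gives $r_{(n+1)\lambda}(1)\in\gr\fp$. So every $r_\lambda(f)$ is nilpotent modulo $\gr\fp$. It follows that $\cA/\fp$ is finite over $\CC[x,y^{\pm1}]$. The dimension is at least $2$ by \eqref{eq:center}.
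\end{proof}

Let $N$ be a common multiple of the $d_i$. For a set $S$ of indices define $\lambda(S)$ by $d\lambda(S)=N\cdot1_S$, and put $\omega(S)=\sum_{k\in S}\omega_k$.

\begin{Lemma}\label{lem:finite}
Let $B\subset\cA$ be a subalgebra containing $y^{\pm N/d_\bv}$, with $R^W$ finite over $B\cap R^W$. Suppose that for each $S$ it contains an element $\sum b_\mu u^\mu$ such that
\begin{enumerate}
\item every $\mu$ that occurs satisfies $0\le d_k\mu_k\le N$ and $\sum\omega_kd_k\mu_k=N\omega(S)$;
\item if $\mu=\lambda(S')$, then $b_\mu$ is a constant multiple of $e_\mu$, and it is nonzero for $S'=S$.
\end{enumerate}
Then $\cA$ is finite over $B$.
\end{Lemma}
\begin{proof}
Write $d_k\mu_k=N\theta_k$. We have $|\theta_k-\theta_l|\le\theta_k(1-\theta_l)+\theta_l(1-\theta_k)$. Summing, we get $H(\mu)\le H(\lambda(S))$, with equality exactly when all $\theta_k\in\{0,1\}$. So the symbol of the given element is a linear combination of the $r_{\lambda(S')}(1)$ with $\lambda(S')$ dominant and $\omega(S')=\omega(S)$.

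Two different such sets $S'$ are not nested, so the corresponding product vanishes by \eqref{eq:gr}. Hence each $r_{\lambda(S)}(1)$ satisfies a monic quadratic equation over $\gr B$. For any dominant $\lambda$, the element $r_\lambda(1)^N$ is a product of such elements and a power of $y^{N/d_\bv}$; take for $S$ the sets $\{k\mid d_k\lambda_k\ge j\}$. Finally, $r_\lambda(f)$ is integral over $R^W[r_\lambda(1)]$, because $f$ is integral over $R^W$. Thus $\gr\cA$ is finite over $\gr B$.
\end{proof}

\section{Unfolding}\label{sec:unfold}

\subsection{Ordinary quivers over $Q$}
An \emph{unfolding} of $Q$ is a quiver $\hat Q$ with all symmetrizers equal to $1$, together with a map from its vertices to $I$. We require that the fiber over $i$ has $n_i=N/d_i$ elements, that no arrow joins distinct vertices of one fiber, and that
\begin{equation}\label{eq:equit}
\la\alpha_a,\hat\alpha_j\ra=d_i\la\alpha_i,\alpha_j\ra,\qquad
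\la\hat\alpha_j,\alpha_a\ra=d_i\la\alpha_j,\alpha_i\ra\qquad(a\text{ over }i).
\end{equation}
Here $\hat\beta$ denotes the pullback of a dimension vector $\beta$.

The \emph{interval unfolding} is defined as follows. The vertices over $i$ are the intervals $[ad_i,(a+1)d_i)$ with $0\le a<n_i$. For an arrow $i\to j$, cut $[0,N)$ into intervals of length $\gcd(d_i,d_j)$. For each of them, draw an arrow from the interval over $i$ containing it to the interval over $j$ containing it.

Suppose that $\beta$ has connected support. The vertices containing a given point of $[0,N)$ form a copy of this support. So the connected components of $\hat\beta$ in the interval unfolding correspond to the $N/d_\beta$ intervals of length $d_\beta$, and they are all isomorphic. By a \emph{component} of $\hat\beta$ we mean the restriction of $\hat\beta$ to one of them.

For any unfolding, let $\hat\cA$ be the Coulomb branch algebra of $(\hat Q,\hat\bv)$. Define $\rho$ by $w_{a,r}\mapsto w_{i,r}$ and $u_{a,r}\mapsto u_{i,r}$ for $a$ over $i$. It is defined on $\hat\cA$ by (C1), and it preserves degrees by \eqref{eq:equit}.

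\begin{Theorem}\label{thm:unfold}
\textup{(1)} For every unfolding, $\rho(\hat\cA)\subset\cA$, and $\cA$ is the normalization of $\rho(\hat\cA)$.

\textup{(2)} For the interval unfolding, $\rho(\hat\cA)=\cA$.
\end{Theorem}
\begin{proof}
Let $\hat\lambda$ be a coweight for $\hat Q$, and put $\lambda_{i,r}=\sum_a\hat\lambda_{a,r}$. Fix $k=(i,r)$ and $l=(j,r')$ with $i\ne j$. By \eqref{eq:equit},
\begin{equation}\label{eq:max}
\sum_{a\to b}\max(\hat\lambda_{a,r}-\hat\lambda_{b,r'},0)\ \ge\ -\la\alpha_i,\alpha_j\ra\max(d_k\lambda_k-d_l\lambda_l,0),
\end{equation}
where the sum is over arrows from the fiber of $i$ to the fiber of $j$. Equality holds exactly when the differences on the left are all $\ge0$ or all $\le0$.

(1) The $R$-module $R\cA\cong R\otimes_{R^W}\cA$ is free, and its $W$-invariant part is $\cA$. So the inclusion can be checked near points of $\ft$ lying on at most one hyperplane $w_k=w_l$. By (C3) for $Q$ and $\hat Q$, we may assume $\sum\bv_i\le2$. If $\bv$ is supported at one vertex $i$, then $\hat\cA=\cA^{\otimes n_i}$ and $\rho$ is multiplication. Otherwise both gauge groups are tori, the algebras are spanned over the polynomial rings by the elements $e_\lambda u^\lambda$, and the inclusion is \eqref{eq:max}.

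The two algebras have the same fraction field by (C1). For finiteness we apply Lemma~\ref{lem:finite}. Given $S$ of dimension vector $\gamma$, take the image of the element $F_{\hat\gamma}(1)$ in \eqref{eq:F} below. Its terms with exponent $\lambda(S')$ come from choosing the same subset at all vertices of each fiber, and for these \eqref{eq:max} is an equality.

(2) Given a dominant $\lambda$, define
\[
\hat\lambda_{a,r}=\left\lfloor\frac{\lambda_{i,r}+a}{n_i}\right\rfloor=\left\lfloor\frac{d_i\lambda_{i,r}+p}{N}\right\rfloor\qquad\text{for any }p\in[ad_i,(a+1)d_i).
\]
Each $\hat\lambda_a$ is dominant, and their sum over the fiber of $i$ is $\lambda_i$. The two ends of an arrow share a point $p$, so the second expression shows that \eqref{eq:max} is always an equality. The same is true for the factors belonging to a single vertex, by dominance. Thus $\rho(e_{\hat\lambda})=e_\lambda$.

The exponents in $\rho(r_{\hat\lambda}(f))$ lie in the convex hull of $W\lambda$, and only $\hat\lambda$ contributes to the vertex $\lambda$. Hence $\rho(r_{\hat\lambda}(f))=r_\lambda(\rho f)$ modulo lower basis elements. The rings $R^{W_{\hat\lambda_a}}$ generate $R^{W_\lambda}$, so $\rho f$ can be any element of $R^{W_\lambda}$. We conclude by induction on $\lambda$.
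\end{proof}

\subsection{Generators}
Let $0\le U\le\hat\bv$. Let $f$ be a polynomial symmetric in the first $U_a$ and in the remaining variables at each vertex $a$. The minuscule monopole operator is
\begin{equation}\label{eq:F}
F_U(f)=\sum_S f_S\prod_{k\in S,\ l\notin S}(w_k-w_l)^{-\la\alpha_k,\alpha_l\ra}\prod_{k\in S}u_k\ \in\hat\cA .
\end{equation}
Here $S$ runs over the sets of indices with dimension vector $U$, and $f_S$ is the corresponding permutation of $f$. Its degree is $\deg f-(U,\hat\bv-U)$.

These elements and $F_{\hat\bv}(1)^{-1}$ generate $\hat\cA$ \cite{Wee}. This follows from \eqref{eq:gr}, by writing a coweight as a sum of indicator functions of nested sets. From now on $\hat Q$ is the interval unfolding unless stated otherwise, and we write $F_U(f)$ also for the image in $\cA$. By Theorem~\ref{thm:unfold}(2), \emph{the $F_U(f)$ and $y^{-1}$ generate $\cA$}.

\section{Leaves}\label{sec:leaves}

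We first determine the leaves of $\cM(\beta)$ that lie over the diagonal. We may assume that $Q$ is the support of $\beta$. If it is disconnected, the components can be translated independently, and there is no such leaf. So assume that $Q$ is connected, and take $N=d_\beta$. Then $\hat Q$ is connected too.

\subsection{The fundamental region}\label{sub:fund}
Call $\beta$ \emph{fundamental} if its support is connected and $(\beta,\alpha_i)\le0$ for all $i$.

\begin{Lemma}\label{lem:fund}
If $\cM(\beta)$ has a leaf over the diagonal, then $\beta$ is simple or fundamental.
\end{Lemma}
\begin{proof}
Suppose $(\beta,\alpha_i)>0$. Then $i$ has no loop. If $\beta=n\alpha_i$, then $\cM(\beta)$ is the smooth variety of based maps $\mathbb P^1\to\mathbb P^1$ of degree $n$ \cite{BFN2}. It is a single leaf, so $n=1$.

Otherwise choose a vertex $j\neq i$. Put
\[
A(z)=\prod_r(z-w_{i,r}),\qquad P(z)=\prod_{l\text{ not at }i}(z-w_l)^{-d_i(\alpha_i,\alpha_l)},\qquad b=2\deg A-\deg P-1 .
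\]
Then $b=d_i(\beta,\alpha_i)-1\ge0$. With $\epsilon_r$ the unit coweight at $(i,r)$, consider the elements
\[
E=\sum_re_{\epsilon_r}u_{i,r},\qquad E'=\sum_rw_{i,r}^b\,e_{-\epsilon_r}u_{i,r}^{-1}
\]
of $\cA$. In $\{E,E'\}$ the coefficient of $u_{i,r}u_{i,r'}^{-1}$ with $r\neq r'$ vanishes, as the two logarithmic derivatives $\pm(w_{i,r}-w_{i,r'})^{-1}$ cancel. The remaining terms give
\[
\{E,E'\}=\pm d_i\sum_r\operatorname{Res}_{z=w_{i,r}}\frac{z^bP(z)}{A(z)^2}\,dz=\pm d_i .
\]
The ideal $\fp$ of a leaf over the diagonal contains $\varphi=\beta_i^{-1}\sum_r w_{i,r}-\beta_j^{-1}\sum_r w_{j,r}$. As $\{E,\varphi\}=(d_i/\beta_i)E$, it contains $E$, and then also $1$. This is a contradiction.
\end{proof}

Let $\beta$ be fundamental. Then so is $\hat\beta$, by \eqref{eq:equit}. We have the identity of Kac \cite{Kac}
\begin{equation}\label{eq:kac}
-(U,\hat\beta-U)=-\sum_a(\hat\beta,\alpha_a)\frac{U_a(\hat\beta_a-U_a)}{\hat\beta_a}
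+\sum_{a\to b}\hat\beta_a\hat\beta_b\Big(\frac{U_a}{\hat\beta_a}-\frac{U_b}{\hat\beta_b}\Big)^2 .
\end{equation}
For $0<U<\hat\beta$ it is nonnegative. It vanishes only if $\beta=n\delta$ and $U$ is a multiple of $\hat\delta$. So $\cA(\beta)$ is nonnegatively graded. Unless $\beta=n\delta$ with $n\ge2$, its degree zero part is $\CC[y^{\pm1}]$, and $\cM^0(\beta)$ is a cone.

By Crawley-Boevey's theorem \cite[Corollary~5.7, Theorem~8.1]{CB}, applied to $\hat\beta$ with deformation parameter zero, one of the following holds.
\begin{enumerate}
\item[(G)] $(U,\hat\beta-U)\le-2$ for all $0<U<\hat\beta$.
\item[(I)] $\beta=n\delta$ for a null root $\delta$ and $n\ge2$.
\item[(II)] The vertices of $\hat Q$ split as $J\sqcup K$, with a single arrow between $J$ and $K$, and $\hat\beta$ equals $1$ at both its ends.
\item[(III)] The vertices split as $J\sqcup K$, with a single arrow between $J$ and $K$, and $\hat\beta$ equals $1$ at its end in $J$. Moreover $K$ is an extended Dynkin quiver, and $\hat\beta|_K$ is $m$ times its null root with $m\ge2$.
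\end{enumerate}
Simple roots satisfy (G) vacuously. A null root satisfies (G), since in that case $-(U,\hat\delta-U)=(U,U)$ is even and positive.

\subsection{Good vectors}
If $\beta$ satisfies (G), then it is good, by the description of the generators.

If $\beta$ is good, then $\cM^0(\beta)$ is a cone without functions of degree $1$. Its vertex is a leaf because the bracket has degree $-2$, and it lies in every leaf closure. Let $L(\beta)\subset\cM(\beta)$ be the corresponding leaf. It is isomorphic to $\BA^1\times\Gm$, with coordinates $x,y$. By Lemma~\ref{lem:dim}, it is the only leaf over the diagonal.

Translation invariant functions of positive degree vanish on $L(\beta)$. So if $\beta$ satisfies (G), then $F_U(f)$ vanishes on $L(\beta)$ for $0<U<\hat\beta$. For $U=0$ and $U=\hat\beta$ it restricts to $f(x,\dots,x)$ and $f(x,\dots,x)\,y$.

Now let $\bv=\beta_1+\dots+\beta_s$, where each $\beta_c$ satisfies (G), and let $N$ be a common multiple of all $d_i$. By (C3), the open part of $\prod L(\beta_c)$ where the $x_c$ are distinct maps to $\cM(\bv)$. Group the terms of \eqref{eq:F} according to the intersections of $S$ with the clusters. The factors joining different clusters are regular there, and can be absorbed in $f$. We obtain
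\begin{equation}\label{eq:res}
F_U(f)\ \longmapsto\ \sum_S f_S\prod_{\substack{(C,c)\in S,\ (C',c')\notin S\\ c\ne c'}}(x_c-x_{c'})^{-\la C,C'\ra}\prod_{(C,c)\in S}y_c .
\end{equation}
Here $S$ runs over the sets of pairs $(C,c)$, with $C$ a component of $\hat\beta_c$, such that $\sum_{(C,c)\in S} C=U$. In $f_S$ the variables of the $c$-th cluster are set equal to $x_c$.

\subsection{Multiples of null roots}
Let $\beta=n\delta$, and apply \eqref{eq:res} to $\beta=\delta+\dots+\delta$. Since $\la\hat\delta,\hat\delta\ra=0$, the operator $F_U(f)$ restricts to zero unless $U=j\hat\delta$. In that case it restricts to $\sum_{|S|=j}f_S\prod_{c\in S}y_c$. These functions, with $(y_1\cdots y_n)^{-1}$, generate the coordinate ring of $\Sym^n(\BA^1\times\Gm)$. So we get a closed Poisson embedding
\[
\Sym^n(\BA^1\times\Gm)\hookrightarrow\cM(n\delta).
\]
Let $L(n\delta)$ be the small diagonal of this symmetric power. It is a leaf. It has coordinates $x,y$ inherited from one factor, with $\{y,x\}=(d_\delta/n)y$.

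The degree zero part of $\cA(n\delta)$ is generated by the $F_{j\hat\delta}(1)$ and the inverse of the last one. These restrict to the elementary symmetric functions of the $y_c$, which are algebraically independent. Hence the fixed locus of the grading lies in $\Sym^n(\BA^1\times\Gm)$.

The grading is nonnegative, so any leaf closure meets this fixed locus. It therefore meets the symmetric power in a nonempty closed Poisson subset, and such a subset contains the small diagonal. Thus $L(n\delta)$ lies in every leaf closure. By Lemma~\ref{lem:dim}, it is the only leaf over the diagonal. Note also that $n\delta$ is not good for $n\ge2$.

\subsection{The remaining cases}
In cases (II) and (III), $\cM^0(\beta)$ is a cone. A leaf over the diagonal would have to be its vertex, by Lemma~\ref{lem:dim}. To exclude this, we find $U$ such that
\[
P=F_U(1),\qquad P'=y^{-1}F_{\hat\beta-U}(1)
\]
have degree $1$ and nonzero bracket. These elements are translation invariant. Their bracket has degree and charge zero, so it is a constant. Below, $\varepsilon\in\{0,1\}$ depends on the direction of the arrow between $J$ and $K$.

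In case (II), take $U=\hat\beta|_J$. Let the ends of the arrow in $J$ and $K$ lie over $i$ and $j$, and put $\chi=w_{i,1}-w_{j,1}$. Then $P=\pm\chi^\varepsilon u^\lambda$ and $P'=\pm\chi^{1-\varepsilon}u^{-\lambda}$, where $\lambda_k$ counts the vertices of $J$ over the vertex of $k$. So $\{P,P'\}=\pm\partial_\lambda\chi$. Sum $1_J(a)-1_J(b)$ over all edges joining some $a$ over $i$ to some $b$ over $j$. By \eqref{eq:equit} this gives $1=-(\alpha_i,\alpha_j)\,\partial_\lambda\chi$. Thus the bracket is nonzero.

In case (III), let $b$ be the end of the arrow in $J$. It has dimension $1$, while all vertices of $K$ have dimension at least $2$. So $b$ does not lie over the image $\bar K$ of $K$, and $K$ is a connected component of the preimage of $\bar K$. Therefore $\beta|_{\bar K}=m\delta$ for a null root $\delta$. Take for $U$ the component of $\hat\delta$ supported on $K$.

Apply \eqref{eq:res} to the decomposition of $\beta$ into $m$ copies of $\delta$ and simple roots. With $x_0$ the coordinate of the simple root under $b$, the elements $P$ and $P'$ restrict to
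\[
\sum_{c=1}^m(x_c-x_0)^\varepsilon y_c,\qquad \sum_{c=1}^m(x_0-x_c)^{1-\varepsilon}y_c^{-1}.
\]
Their bracket is $\pm md_\delta\ne0$.

Altogether we have proved the following.

\begin{Proposition}\label{prop:diag}
The variety $\cM(\beta)$ has a leaf over the diagonal if and only if $\beta\in\Sigma$. This leaf $L(\beta)$ is unique, is isomorphic to $\BA^1\times\Gm$, and lies in the closure of every leaf. A vector is good if and only if it has connected support, is simple or fundamental, and satisfies \textup{(G)}.
\end{Proposition}

\subsection{Classification}
A \emph{decomposition} of $\bv$ is a multiset $\tau=\{\beta_1,\dots,\beta_s\}$ of elements of $\Sigma$ with sum $\bv$. We say that $\tau'$ \emph{refines} $\tau$ if it is a union of decompositions of the $\beta_c$.

\begin{Theorem}\label{thm:leaves}
\textup{(1)} There is a bijection $\tau\mapsto L_\tau$ from decompositions of $\bv$ to symplectic leaves of $\cM(\bv)$. The leaf $L_\tau$ has dimension $2s$. Its general point lies over a divisor $\sum\beta_c[x_c]$ with distinct $x_c$.

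\textup{(2)} $L_\tau\subset\overline{L_{\tau'}}$ if and only if $\tau'$ refines $\tau$.

\textup{(3)} The transversal slice to $L_\tau$ is the germ of $\prod_c\cM^0(\beta_c)$ at a point corresponding to $\prod L(\beta_c)$. For good $\beta_c$, the factor is a cone and the point is its vertex.
\end{Theorem}
\begin{proof}
Given $\tau$, let $Z_\tau$ be the closure of the image of $\prod L(\beta_c)$ under (C3). It is an irreducible Poisson subvariety of dimension $2s$, so it is the closure of a leaf $L_\tau$. Its image under $\pi$ determines $\tau$.

Conversely, let $Z$ be a leaf closure, and let $\sum\beta_c[x_c]$ be the image of a general point. By (C3), near this point $Z$ is a product of leaf closures in the $\cM(\beta_c)$. They lie over the diagonals, since the clusters do not split at nearby points of $Z$. Proposition~\ref{prop:diag} shows that $\beta_c\in\Sigma$ and $Z=Z_\tau$. This proves (1). Part (3) follows from (C3) and \eqref{eq:center}.

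For (2), pull $Z_{\tau'}$ back to the chart $\prod\cM(\beta_c)$. By (1), its irreducible components are the products $\prod Z_{\tau_c}$, where $\tau_c$ is a decomposition of $\beta_c$ and $\tau'=\bigsqcup\tau_c$. Each such product contains $\prod L(\beta_c)$, by Proposition~\ref{prop:diag}.
\end{proof}

For a framed theory, the part containing $\alpha_\infty$ is the decay product in the language of \cite{BSZ}. The other non-simple parts arise by fission.

\section{Closures}\label{sec:closure}

Fix a decomposition $\tau$. Let $\gamma$ run over its distinct parts, and let $\mathbf m=(m_\gamma)$ be their multiplicities. Put
\[
d'_\gamma=d_\gamma\ \text{ if $\gamma$ is good},\qquad d'_\gamma=d_\delta/n\ \text{ if }\gamma=n\delta .
\]
After rescaling the $d_i$, we may assume that these are integers.

Let $Q_\tau$ be the quiver with vertices $\gamma$ and symmetrizers $d'_\gamma$ whose symmetric form is $(\gamma,\gamma')$. It has $1-d'_\gamma\la\gamma,\gamma\ra$ loops at $\gamma$, and $-(\gamma,\gamma')\gcd(d'_\gamma,d'_{\gamma'})$ edges between distinct $\gamma,\gamma'$. These numbers are integers, because $d'_\gamma\la\gamma,\cdot\,\ra$ and $d'_\gamma\la\,\cdot,\gamma\ra$ are integral on $\ZZ^I$. They are nonnegative, because each part is simple or fundamental. Orient the edges by a total order on the parts.

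\begin{Theorem}\label{thm:closure}
The normalization of $\overline{L_\tau}$ is Poisson isomorphic to the Coulomb branch of $Q_\tau$ with dimension vector $\mathbf m$.
\end{Theorem}
\begin{proof}
Over the divisors $\sum\beta_c[x_c]$ with distinct $x_c$, the variety $\overline{L_\tau}$ is the quotient of an open subset of $\prod L(\beta_c)$ by $\prod S_{m_\gamma}$. It has coordinates $x_c,y_c$ with $\{y_c,x_c\}=d'_{\beta_c}y_c$. Let $B$ be the coordinate ring of $\overline{L_\tau}$.

Formula \eqref{eq:res} also holds for parts $n\delta$, if we count each component of $\hat\delta$ with $n$ labelled copies. To see this, replace $n\delta$ by $n$ parts $\delta$ and then set their coordinates equal. No factor joins these parts, so no pole occurs.

Define an ordinary quiver $\hat Q_\tau$ as follows. Its vertices over $\gamma$ are the $N/d'_\gamma$ components $C$ just described. There are $1-\la C,C\ra$ loops at $C$. Vertices $C,C'$ over different parts are joined by $-(C,C')$ arrows, oriented as in $Q_\tau$. Distinct vertices over the same part satisfy $\la C,C'\ra=0$, and we do not join them. By \eqref{eq:equit}, for $C$ over $\gamma$,
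\[
\la C,\hat\gamma'\ra=d'_\gamma\la\gamma,\gamma'\ra,\qquad \la\hat\gamma',C\ra=d'_\gamma\la\gamma',\gamma\ra .
\]
Hence $\hat Q_\tau$ is an unfolding of $Q_\tau$.

Let $\vartheta$ denote the form $\la\ ,\ \ra$ computed in $\hat Q$ minus the one computed in $\hat Q_\tau$, and likewise for $Q$ and $Q_\tau$. It is antisymmetric, and it vanishes on vertices over the same part. Put
\[
w_c=x_c,\qquad u_c=y_c\prod_{c'\ne c}(x_c-x_{c'})^{-d'_{\beta_c}\vartheta(\beta_c,\beta_{c'})} .
\]
By antisymmetry this change of variables preserves the Poisson bracket.

Rewrite \eqref{eq:res} in the new variables. The extra factors joining two elements of $S$ cancel, up to a sign that depends only on the dimension vector of $S$ on $\hat Q_\tau$. So the right side of \eqref{eq:res} becomes a signed sum of images of operators \eqref{eq:F} for $\hat Q_\tau$. By Theorem~\ref{thm:unfold}(1), $B$ is contained in the Coulomb branch algebra $\cA_\tau$ of $(Q_\tau,\mathbf m)$. The two algebras have the same fraction field.

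It remains to apply Lemma~\ref{lem:finite} to $B\subset\cA_\tau$, with $\omega_\gamma=\sum_i\gamma_i/d_i$. The symmetric polynomials in the $x_c$ are finite over the image of $R^W$, and $F_{\hat\bv}(1)^{\pm1}$ gives the required units. For a set $S$ of parts with sum $\beta$, take the restriction of $F_{\hat\beta}(1)$. Condition (1) of the lemma holds because the entries of a component $C$ over $\gamma$ add up to $d'_\gamma\omega_\gamma$. The terms with exponent $\lambda(S')$ come from the sets $S'$ of parts with sum $\beta$, and their coefficients are $\pm e_{\lambda(S')}$. This is condition (2). Hence $\cA_\tau$ is finite over $B$, and it is normal by (C1).
\end{proof}

\section{Isolated singularities}\label{sec:isolated}

\subsection{Minimal vectors}
Call $\beta$ \emph{minimal} if it is minimal among the non-simple elements of $\Sigma$ for the coordinatewise order. By Theorem~\ref{thm:leaves}, the singular locus of $\cM^0(\beta)$ is finite and nonempty exactly when $\beta$ is minimal.

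\begin{Corollary}\label{cor:min}
Let $L_\tau\subset\overline{L_{\tau'}}$ be adjacent leaves. Each branch of the transversal slice to $L_\tau$ in $\overline{L_{\tau'}}$ has a normalization that is either smooth or a singular germ of $\cM^0(\beta)$, for a minimal vector $\beta$ of $Q_{\tau'}$.
\end{Corollary}
\begin{proof}
The slice is smooth outside the origin. By Theorem~\ref{thm:closure}, the product of a normalized branch with a disk is a germ of a Coulomb branch of $Q_{\tau'}$. If the germ is singular, its singular locus is the disk, which is then part of a leaf adjacent to the open one. By Theorem~\ref{thm:leaves}, such a leaf has one minimal part, and its other parts are simple.
\end{proof}

Let $\beta$ be minimal. If a vertex with a loop has $\beta_i\ge2$, then $\beta=2\alpha_i$ and $\cM^0(\beta)$ is a surface. Loops at vertices of dimension $1$ do not affect the Coulomb branch, and can be erased. If all $\beta_i\le1$, the variety is hypertoric, and we refer to \cite{BLSS1} for this case.

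So assume that $Q$ is the support of $\beta$, that it has no loops, and that $K=\{i\mid\beta_i\ge2\}$ is nonempty. For $i\ne j$ put $n_{ij}=-d_i(\alpha_i,\alpha_j)$. When $Q$ is a tree without multiple edges, define
\[
\phi\colon\ZZ^I\to\ZZ^{\{\text{arrows}\}},\qquad \phi(\lambda)_{i\to j}=n_{ij}\lambda_i-n_{ji}\lambda_j .
\]

\begin{Theorem}\label{thm:list}
Under these assumptions, $\beta$ is minimal if and only if $Q$ is a tree without multiple edges, $\phi$ is surjective, every vertex outside $K$ is an end of $Q$ attached to $K$, and one of the following holds.
\begin{enumerate}
\item[(A)] $K=\{i\}$ and $\beta_i=2$. The numbers $n_{ij}$ form one of the multisets
\[
(\ell)\text{ with }\ell\ge4,\quad(3,3),\quad(3,2),\quad(3,1),\quad(2,2),\quad(2,1,1),\quad(1,1,1,1).
\]
\item[(B)] $K$ is a path with at least two vertices, all of dimension $2$. Each inner vertex $i$ of $K$ has just two neighbors, both with $n_{ij}=1$. Each end $i$ of $K$, with neighbor $j\in K$, is of one of two kinds. Either $n_{ij}\in\{2,3\}$ and $i$ has no other neighbor, or $n_{ij}=1$ and the other neighbors $e$ satisfy $\sum_e n_{ie}=2$.
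\item[(C)] $Q$ is a star with center $o$, and $n_{ij}=1$ for all $i\in K\setminus\{o\}$ and all neighbors $j$ of $i$. If the arm through $j$ is repeated $n_{oj}$ times, we obtain the affine diagram $E_6^{(1)}$, $E_7^{(1)}$ or $E_8^{(1)}$, and $\beta$ is its null root.
\end{enumerate}
\end{Theorem}
\begin{proof}
\emph{Step 1: vectors with entries at most $1$.} The indicator vector of a cycle or of a multiple edge is good, because a nonconstant $d\lambda$ jumps across at least two of its edges. So a minimal $\beta$ lives on a tree without multiple edges.

For a subtree $T$, the indicator vector $1_T$ has $2\Delta(\lambda)=\|\phi_T(\lambda)\|_1$, where $\phi_T$ is the map $\phi$ for $T$. If $\phi$ is surjective, so is $\phi_T$, and $1_T$ is not good unless it is simple. If $\phi$ is not surjective, choose a minimal $T$ with $\phi_T$ not surjective. Then the image of $\phi_T$ contains no unit vector. Otherwise its cokernel would be the sum of the cokernels for the two subtrees obtained by deleting that edge. So $1_T$ is good. Hence surjectivity of $\phi$ is necessary, and we assume it from now on.

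\emph{Step 2: reduction to inequalities.} Call $\gamma\le\beta$ \emph{admissible} if it has an entry $\ge2$, and $\sum_jn_{ij}\gamma_j\ge2\gamma_i$ whenever $\gamma_i\ge2$. By Step 1 and Lemma~\ref{lem:fund}, every non-simple element of $\Sigma$ below $\beta$ is admissible.

Conversely, let $\gamma$ be admissible. Restrict it to a connected component of $\{i\mid\gamma_i\ge2\}$ together with the adjacent vertices. The result is fundamental. It has no adjacent vertices of dimension $1$, so it is not of type (II). In the other three cases it dominates a non-simple element of $\Sigma$.

Thus $\beta$ is minimal if and only if it is a minimal admissible vector. In that case $K$ is connected, and the other vertices are ends attached to it. Put $\nu_i=\sum_jn_{ij}$. If $\nu_i\ge4$ for some $i\in K$, then $2\alpha_i$ plus the sum of the neighbors of $i$ is admissible. This, or $|K|=1$, leads to (A). So assume that $|K|\ge2$ and $\nu_i\le3$ on $K$.

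\emph{Step 3: $\max\beta_i=2$.} The path joining two ends of $K$, with the neighbors of these two ends, supports an admissible vector. So $K$ is a path, and its inner vertices have no other neighbors. If an inner vertex had $n_{ij}\ge2$, we could delete everything on its other side. The description of the ends follows from $\nu_i\le3$ and minimality. This gives (B).

Conversely, the vectors in (A) are clearly minimal admissible. For those in (B), a proper subpath of $K$ has an end $i$ at which $\sum_j n_{ij}\gamma_j\le3$, and no vertex outside $K$ can be deleted.

\emph{Step 4: $\max\beta_i\ge3$.} Call $i\in K$ \emph{special} if $\nu_i=3$ or some $n_{ij}=2$. Two special vertices would give a smaller admissible vector, with entries $2$ on the path joining them and $1$ on the adjacent vertices. So $Q$ is a star with a center $o\in K$, and $n_{ij}=1$ on the edges at all other $i\in K$. Repeat the arms with multiplicities $n_{oj}$. There are then $\nu_o\le3$ arms.

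Suppose that the $t$-th arm has $p_t-1$ vertices, and extend $\beta$ by zero beyond its end. Along the arm, the successive drops of $\beta$ are positive and weakly decreasing. So the entry at distance $h$ from $o$ is at least $p_t-h$. If $a_t$ is the first drop, then $\beta_o\le p_ta_t$.

The inequality at $o$ forces $\nu_o=3$ and $a_1+a_2+a_3\le\beta_o$. Hence $\sum1/p_t\le1$. Order the arms so that $p_1\le p_2\le p_3$.
\begin{itemize}
\item If $p_1\ge3$, then $\beta$ dominates the null root of $E_6^{(1)}$.
\item If $p_1=2$ and $p_2\ge4$, the entry on the first arm is at least $a_2+a_3\ge2$. So $\beta$ dominates the null root of $E_7^{(1)}$.
\item If $p_1=2$ and $p_2=3$, then $p_3\ge6$, $\beta_o\ge6$, and $a_1\ge\beta_o/2>a_2\ge2$. The entry on the first arm is at least $a_2+a_3\ge3$. The entries on the second are at least $a_1+a_3\ge4$ and $a_1-a_2+a_3\ge2$. So $\beta$ dominates the null root of $E_8^{(1)}$.
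\end{itemize}
In each case the null root takes equal values on repeated arms, so it is an admissible vector on $Q$ and equals $\beta$. Conversely, the vectors in (C) are minimal, since the only fundamental vectors of an affine diagram are the multiples of its null root.
\end{proof}

\subsection{Fundamental groups}
Let $\beta$ be as in Theorem~\ref{thm:list}. It is good, so $X=\cM^0(\beta)$ is a cone, singular only at its vertex $0$.

\begin{Proposition}\label{prop:pi1}
$X\setminus\{0\}$ is simply connected.
\end{Proposition}
\begin{proof}
The map $\pi$ sends $X\setminus\{0\}$ to an affine space. Its general fiber is the torus $\{u^\zeta=1\}$, which is connected with fundamental group $\zeta^\perp\subset\bigoplus_k\ZZ\epsilon_k$. By (C3), near a general point of a hyperplane $w_k=w_l$ there are two nontrivial local models, obtained by fixing the remaining coordinates.

If $k,l$ belong to adjacent vertices $i,j$, the model is $\cM^0(\alpha_i+\alpha_j)=\BA^2$, fibered by the product of the coordinates. If they belong to one vertex, the model is $\cM^0(2\alpha_i)=\{b_0^2-qb_1^2=1\}$, fibered by $q$. This smooth surface contains $\BA^2$ as the open set parametrized by $(b_1,(b_0-1)/b_1^2)$.

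Both surfaces are simply connected. By scaling, so are their parts over a small disk. Hence the loops $n_{ij}\epsilon_k-n_{ji}\epsilon_l$ in the first case, and $\epsilon_k-\epsilon_l$ in the second, are contractible in $X\setminus\{0\}$. They generate $\zeta^\perp$, since surjectivity of $\phi$ means that its rows span a saturated sublattice of corank one.

The models also show that $\pi$ is smooth at some point of each fiber outside codimension two in the base. By Nori's lemma \cite[Lemma~1.5]{Nor}, the fundamental group of the general fiber then surjects onto $\pi_1(X\setminus\{0\})$.
\end{proof}

\subsection{Examples in all dimensions}
For $n\ge3$ we define $X_n=\cM^0(\beta)$, of dimension $2n$, as follows. Let $k=\lfloor n/2\rfloor$. Take a path of $k$ vertices of dimension $2$, and call its first vertex $o$.
\begin{itemize}
\item If $n$ is odd, attach two vertices of dimension $1$ to the last vertex. Put $d_o=3$, and all other $d_i=1$.
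\item If $n$ is even, attach one vertex of dimension $1$ with $d_i=1$ to the last vertex. Put $d_o=6$, and $d_i=2$ on the rest of the path.
\end{itemize}
For $n\ge4$ these are the quivers called $gb$ and $gd$ in \cite{BLSS2}.

\begin{Theorem}\label{thm:new}
$X_n$ has an isolated symplectic singularity with trivial local fundamental group. As a Poisson germ, it is isomorphic neither to a minimal nilpotent orbit closure nor to a hypertoric cone.
\end{Theorem}
\begin{proof}
The vector $\beta$ is of type (A) for $n=3$, and of type (B) otherwise. Root the tree at $o$. Each coordinate of $\phi$ has coefficient $\pm1$ at the vertex farther from $o$, so $\phi$ is surjective. The first assertion follows from Theorem~\ref{thm:list} and Proposition~\ref{prop:pi1}.

Let $\fm$ be the ideal of the vertex. The Lie algebra $\mathfrak g=\fm/\fm^2$ is an invariant of the Poisson germ. Its part $\mathfrak n$ of degree $>2$ is an ideal acting nilpotently, and $\mathfrak g/\mathfrak n=\cA^0_2$. The space $\cA^0_2$ is spanned by the $F_U(1)$ of degree $2$ and by the space $\mathfrak h$ of translation invariant linear forms in $R^W$. We have $\dim\mathfrak h=|I|-1<n$.

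The unfolding with $N=d_\beta$ has one vertex over $o$, and $(\hat\beta,\alpha_o)=-2$ there. It contains three edge-disjoint paths from this vertex to vertices of dimension $1$. If $U_o=1$, the first sum in \eqref{eq:kac} contributes $1$, and each path contributes at least $1/2$. So an operator $F_U(1)$ of degree $2$ has $U_o\in\{0,2\}$.

In particular, all elements of degree $2$ have even charge at $o$, as does $y$. The nonzero element $F_{\alpha_o}(1)$ has odd charge at $o$. So $\cA^0$ is not generated in degree $2$, and $\mathfrak n\ne0$. For a minimal nilpotent orbit closure, $\fm/\fm^2$ is a simple Lie algebra, so that case is excluded.

Moreover, if $0<U<\hat\beta$ and $U_o\in\{0,2\}$, the charge of $F_U(1)$ is not proportional to that of $y$. So $\mathfrak h$ acts diagonalizably on $\cA^0_2$ with zero weight space $\mathfrak h$, and it is a Cartan subalgebra.

For a hypertoric cone, the moment map gives an $n$-dimensional abelian subalgebra of $\mathfrak g$ acting faithfully and semisimply on $\mathfrak g$. It meets $\mathfrak n$ trivially. Its image in $\cA^0_2$ is abelian and consists of semisimple elements, so it lies in a Cartan subalgebra. This contradicts $\dim\mathfrak h<n$.
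\end{proof}

\appendix
\section{Folding}\label{sec:fold}

Let a finite group $\Gamma$ act on an ordinary quiver $\hat Q$, preserving $\hat\bv$. Assume that no arrow joins distinct vertices of one orbit. Let $I$ be the set of orbits, and let $d_i$ be the order of a stabilizer. Then \eqref{eq:equit} defines a quiver $Q$ with symmetrizers, of which $\hat Q$ is an unfolding. The group acts on $\hat\cM=\Spec\hat\cA$ by permuting variables. Theorem~\ref{thm:unfold} gives a finite morphism $\cM(\bv)\to\hat\cM^\Gamma$, birational onto its image.

\begin{Theorem}\label{thm:fold}
The fixed locus $\hat\cM^\Gamma$ is irreducible, and $\cM(\bv)$ is the normalization of $(\hat\cM^\Gamma)_{\mathrm{red}}$. If $\hat Q$ is the interval unfolding, then $\cM(\bv)\cong(\hat\cM^\Gamma)_{\mathrm{red}}$.
\end{Theorem}

The last case includes the foldings of $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ onto the types $BCFG$, with any invariant framing.

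\begin{proof}
By Theorem~\ref{thm:unfold}, it suffices to show that each irreducible component $Z$ of $\hat\cM^\Gamma$ lies in the image of $\cM(\bv)$. Let $\fp$ be the ideal of $Z$. For $f\in\hat\cA^\Gamma$, the derivation $\{f,\cdot\}$ preserves the ideal of the fixed point scheme. Hence it preserves its minimal prime $\fp$.

Applying (C3) at a general point of $Z$, we may assume that $Z$ lies over the diagonal. Then the support of $\bv$ is connected. If it is a single vertex $i$, then $\hat\cM=\cM(\bv)^{n_i}$ and the claim is clear. Otherwise, use the proof of Lemma~\ref{lem:fund} with $E,E',\varphi$ summed over $\Gamma$. It shows that $\bv$ is fundamental. The components of $\hat\bv$ are permuted transitively. Replacing $\Gamma$ by the stabilizer of one of them, we may assume that $\hat\bv$ has connected support.

Next, $\dim Z\le2$. To see this, follow the proof of Lemma~\ref{lem:dim} for $\hat\cA$, with all $\omega_a=1$. If $\lambda$ is $\Gamma$-invariant, we can choose $r_\lambda(1)$ invariant, and the proof applies unchanged. If $\sigma\lambda\ne\lambda$ for some $\sigma\in\Gamma$, then $\lambda$ and $\sigma\lambda$ are not comonotone, as they have the same multiset of entries. In that case $r_\lambda(f)^2\equiv r_\lambda(f)\,r_{\sigma\lambda}(\sigma f)=0$ modulo $\gr\fp$.

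Therefore $Z$ comes from a point of $\hat\cM^0$ fixed by the grading. Suppose first that $\hat\cM^0$ is a cone. Then this point is the vertex. The image of $\cM(\bv)$ is closed and stable under the grading, translation and scaling, so it contains $Z$.

Otherwise $\hat\bv=n\hat\delta$, and $Z$ lies in $\Sym^n L(\hat\delta)$ by \S\ref{sec:leaves}. The image of $\cM(\delta)$ contains $L(\hat\delta)$, by the argument just given for cones. By (C3), the image of $\cM(n\delta)$ contains a dense subset of the symmetric power, and hence all of it.
\end{proof}

\begin{Remark}
The reduced fixed locus need not be normal. Let $Q$ be the path with $d=(3,1,2)$ and $\bv=(1,1,1)$, so that the two definitions in \cite{NW} agree. Let $\Gamma=\ZZ/6$ act on the unfolding with fibers $\ZZ/2$, $\ZZ/6$, $\ZZ/3$, where the edges are given by reduction.

Take $\lambda=(1,2,1)$. If $e_\lambda u^\lambda$ lay in $\rho(\hat\cA)$, some lift $\hat\lambda$ would give equality in \eqref{eq:max} on both edges. The second edge forces $\hat\lambda_2$ to be the pullback of $\hat\lambda_3$. The first edge then forces $\min\hat\lambda_1\ge\max\hat\lambda_3$. This is impossible, since $\hat\lambda_1$ and $\hat\lambda_3$ both have sum $1$.
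\end{Remark}

\begin{Remark}
The fixed point scheme need not be reduced. Take the null root of $D_4^{(1)}$, with center $o$, and let a generator $\sigma$ of $\ZZ/4$ rotate the four legs. Write $F_{ab}=F_{\alpha_o+\alpha_a+\alpha_b}(1)\in\hat\cA$. The element
\[
F_{12}+F_{23}+F_{34}+F_{41}-2F_{13}-2F_{24}
\]
is nonzero, invariant, and of degree $2$. The ideal of the fixed point scheme has degree two part $(1-\sigma)\hat\cA_2$, so it does not contain this element. But the element is killed by $\rho$, so it is nilpotent on the fixed point scheme.
\end{Remark}

\end{document}
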